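\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Rset}{\mathbf{R}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Tcal}{\mathcal{T}}

\begin{document}
\title{On the Complexity of Multidimensional Parametric Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Parametric search minimizes a convex piecewise affine function of $d$ variables exactly, by simulating a program that evaluates it with at most $T$ affine comparisons. The classical methods simulate $O(T^{d+1})$ steps of that program. We show that the optimal number of steps is $\Theta(T^{d+1}/\log^{d-1}T)$ for every fixed $d$. The upper bound comes from a deterministic algorithm that explores the critical regions of many subproblems at once. The lower bound holds for randomized algorithms. When $d$ grows, the optimum is $T^{\Theta(d)}$ for $d\le T^{1/2-\varepsilon}$, and it is exponential in $d$ already for $T=O(d^2)$. As a result, no black-box reduction from optimization to separation is strongly polynomial, even if it sees every comparison that the separation routine makes.
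\end{abstract}

\section{Introduction}
\label{sec:intro}

Many optimization problems become easy once a few linking variables or Lagrange multipliers are fixed. The optimal cost is then a convex piecewise affine function of these $d$ parameters. It may have exponentially many pieces, but a fast program evaluates it. The ellipsoid method \cite{GLS} minimizes such a function in a number of iterations that depends on the length of its coefficients. \emph{Parametric search} removes that dependence. It runs the program on the unknown minimizer, and settles each comparison by solving a problem of lower dimension.

Megiddo \cite{Meg79} introduced the method for one parameter. If the program takes $T$ steps, the search takes $O(T^2)$. Cohen and Megiddo \cite{CM} and Norton, Plotkin and Tardos \cite{NPT} extended it to fixed $d$, with the bound $O(T^{d+1})$. Later improvements require more structure. One line of work uses a parallel evaluation program \cite{Meg83,Cole,AFB}, and its exponent still grows with $d$. Another uses problems that split into smaller problems of the same kind \cite{Chan}. For a general program, the original bounds are still the ones in use; see \cite{CEHRW,CT}.

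These works leave open whether the exponent must grow with the dimension. We know of no lower bound on the question. It has become more pressing now that explicit linear programs are solvable in strongly polynomial time; see \cite{SPLP}, which credits that result to OpenAI and sharpens it. One may hope that the same holds for every function, or polytope, that comes with a strongly polynomial evaluation or separation routine.

We approach the question through \emph{critical region exploration}, which Guo, Bose and Tong \cite{GBT} devised to schedule power flows between independently operated areas. Their coordinator obtains the region around its current point on which the cost is affine, and minimizes the cost over that whole region. It then uses the gradients collected so far to move into a region that it has not seen. Our starting point is that each execution path of an evaluation program describes such a region.

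\subsection*{Our contribution}
We settle the question for methods that access the program by simulating it. Section \ref{sec:model} defines the model and states the main result. Section \ref{sec:alg} gives an algorithm that saves a factor $\log^{d-1}T$ over the classical bound. It looks $\Theta(\log T)$ comparisons ahead and lets all the resulting subproblems share their evaluations. Section \ref{sec:lower} shows that this saving is the largest possible, and that the dependence on $d$ is exponential. We conclude in Section \ref{sec:conclusion}. Most proofs are in the appendices.

Several ingredients are borrowed. Minimizing over a region and excluding it through its gradient is the mechanism of \cite{GBT}. Affine minorants are used to settle comparisons in \cite{CM}. Sharing one decision among many pending comparisons goes back to \cite{Meg83}, and cutting at a centerpoint is a standard device; see \cite{BO}. Hiding data behind a random address is familiar from query complexity, for example from \cite{ABK}.

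\section{Computational model}
\label{sec:model}

Let $\Ycal\subset\Rset^d$ be a polytope with nonempty interior, and let $J:\Ycal\to\Rset$ be convex and continuous. An \emph{evaluator} of depth $T$ for $J$ is a rooted binary tree of depth at most $T$. Each internal node $\nu$ is labeled with an affine function $g_\nu$. A point $y$ moves from $\nu$ to one child if $g_\nu(y)\ge0$, and to the other child otherwise. Each leaf $\lambda$ is labeled with an affine function $f_\lambda$, and $J(y)=f_\lambda(y)$ whenever $y\in\Ycal$ reaches $\lambda$. This tree describes any program whose tests and output are affine in $y$.\footnote{A three-way sign test takes two levels of the tree.}

A \emph{solver} knows $d$, $T$ and $\Ycal$, and must output a minimizer of $J$. In one \emph{step}, it inspects the root or a child of a node that it has already inspected. It learns the label of that node and whether the node is a leaf. Thus, a solver can run the program on a point, run it symbolically, choose the outcomes of comparisons at will, and resume from any earlier state. All its other computations are exact and free. The methods in \cite{Meg79,CM,NPT} access the program in this way.

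Let $Q(d,T)$ be the infimum, over randomized solvers that are correct with probability at least $2/3$ on every instance, of the worst-case expected number of steps. Logarithms are to base two.

\begin{theorem}
\label{thm:main}
The following statements hold.
\begin{enumerate}
\item[(a)] For every fixed $d\ge1$,
$$Q(d,T)=\Theta\left(\frac{T^{d+1}}{\log^{d-1}T}\right),$$
and a deterministic solver attains this bound.
\item[(b)] For every fixed $\varepsilon>0$, all large $T$ and all $d\le T^{1/2-\varepsilon}$, we have $Q(d,T)=T^{\Theta(d)}$.
\item[(c)] For every $d$, we have $Q(d,36d^2)\ge 2^d/4$.
\end{enumerate}
\end{theorem}

In particular, the quadratic overhead of Megiddo's original method is optimal, and no solver takes $h(d)\,T^{O(1)}$ steps for any function $h$.

\section{A faster parametric search}
\label{sec:alg}

Call a node \emph{regular} if the set of points of $\Ycal$ that reach it has nonempty interior. For a regular node $\nu$, let $\Pcal^\nu$ be the polytope cut from $\Ycal$ by the comparisons on the path to $\nu$, with each strict inequality made weak. The labels on that path determine both $\Pcal^\nu$ and the regularity of $\nu$. We refer to the polytopes of the regular leaves as \emph{critical regions}.

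\begin{lemma}
\label{lem:regions}
If $\nu$ is a regular internal node, then $\Pcal^\nu$ is the union of the polytopes of its regular children. If $\lambda$ is a regular leaf, then $f_\lambda=J$ on $\Pcal^\lambda$, and $f_\lambda\le J$ on $\Ycal$.
\end{lemma}

See Appendix \ref{app:lemmas} for the proof.

\subsection{Solution via critical region exploration}

The solver maintains a set $\Dcal$ of regular leaves, a value $J^*$ and a point $y^*$. Initially, $\Dcal$ is empty and $J^*=\infty$. To \emph{record} a regular leaf $\lambda$, it adds $\lambda$ to $\Dcal$ and minimizes $f_\lambda$ over $\Pcal^\lambda$. If the minimum is less than $J^*$, it replaces $J^*$ and $y^*$ with that minimum and a minimizer. Define
$$\Kcal:=\{y\in\Ycal \mid f_\lambda(y)<J^* \text{ for all }\lambda\in\Dcal\}.$$
This set is convex and never grows. By Lemma \ref{lem:regions}, it contains every $y$ with $J(y)<J^*$. Hence, $y^*$ is optimal as soon as $\Kcal$ is empty. After $\lambda$ is recorded, $J^*\le f_\lambda(z)$ for all $z\in\Pcal^\lambda$. Therefore,
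\begin{equation}
\label{eq:cut}
\Kcal\cap\{y \mid f_\lambda(y)\ge f_\lambda(z)\}=\emptyset\quad\text{for every } z\in\Pcal^\lambda.
\end{equation}
In particular, $\Kcal$ misses the entire region $\Pcal^\lambda$.

To \emph{probe} a point $z\in\Ycal$, the solver descends from the root through regular nodes whose polytopes contain $z$, and records the leaf that it reaches. Lemma \ref{lem:regions} makes this possible in at most $T+1$ steps. Where \cite{GBT} moves along a least-norm direction, we probe a centerpoint. Rado's theorem \cite{Rado} states that every finite nonempty $X\subset\Rset^d$ has a \emph{centerpoint} $z$ in its convex hull: each closed halfspace that contains $z$ contains at least $|X|/(d+1)$ points of $X$. By \eqref{eq:cut}, probing $z$ excludes that many points of $X$ from $\Kcal$.

Fix a lookahead $k$ with $1\le k\le T$. A \emph{task} is a pair $(\nu,R)$, where $\nu$ is an inspected regular node and $R\subseteq\Pcal^\nu$ is a nonempty polytope. Its goal is to make $\Kcal$ miss $R$. The \emph{successors} of an internal node $\nu$ are its regular descendants that are $k$ levels below it, together with the regular leaves below it at a smaller distance. Their polytopes cover $\Pcal^\nu$. The \emph{walls} of $(\nu,R)$ are the tasks
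$$\left(\mu,\ R\cap\Pcal^\mu\cap\{y\mid g(y)=0\}\right)$$
with a nonempty polytope, where $\mu$ is a successor of $\nu$, and $g$ is a comparison on the path from $\nu$ to $\mu$ that does not vanish identically on $R$. A task has at most
$$N:=k2^k$$
walls. Their polytopes have smaller dimension than $R$.

\begin{lemma}
\label{lem:walls}
Suppose that $\Kcal$ meets $R$, but misses the polytope of every wall of $(\nu,R)$. Then, $\Kcal\cap R\subseteq\Pcal^\mu$ for some successor $\mu$ of $\nu$.
\end{lemma}

The proof is in Appendix \ref{app:lemmas}. The lemma lets a task advance $k$ levels once its walls are done. Algorithm \ref{alg:explore} treats the walls of all current tasks in a single recursive call. The solver inspects the root, calls $\textsc{Explore}(\{(\text{root},\Ycal)\},d)$, and outputs $y^*$.

\begin{algorithm}[t]
\caption{$\textsc{Explore}(\Tcal,j)$, for a set $\Tcal$ of tasks of dimension at most $j$.}
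\label{alg:explore}
\begin{algorithmic}[1]
\If{$j=0$}
  \While{the set $X$ of points of tasks in $\Tcal$ that lie in $\Kcal$ is nonempty}
     \State Probe a centerpoint of $X$.
  \EndWhile
  \State \Return
\EndIf
\Loop
  \State Record every leaf that is the node of a task in $\Tcal$. \label{step:record}
  \State Delete from $\Tcal$ every task whose polytope misses $\Kcal$. \Return if $\Tcal$ is empty. \label{step:delete}
  \State For each $(\nu,R)\in\Tcal$, inspect the nodes up to $k$ levels below $\nu$. \label{step:look}
  \State Call $\textsc{Explore}(\{\text{all walls of all tasks in }\Tcal\},\,j-1)$. \label{step:call}
  \State Delete from $\Tcal$ every task whose polytope misses $\Kcal$.
  \State Replace each $(\nu,R)\in\Tcal$ with $(\mu,R\cap\Pcal^\mu)$, where $\mu$ is given by Lemma \ref{lem:walls}. \label{step:advance}
\EndLoop
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the algorithm}

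The next result bounds the cost for every choice of lookahead. We prove it in Appendix \ref{app:upper}.

\begin{theorem}
\label{thm:upper}
Let $t:=\lceil T/k\rceil$. The solver outputs a minimizer of $J$ after
$$O\left(d\,(tN)^d+d^2k\,T\,t^d\right)$$
steps, where the implied constant is absolute.
\end{theorem}

The first term pays for looking ahead, and the second pays for the probes. The number of tasks is exponential in $k$, but it enters the second term only through its logarithm. We can therefore raise $k$ to a small multiple of $\log T$ before the first term matters.

\subsection{An illustration of the algorithm}

Let $d=2$, and suppose that the next $k$ levels of the evaluator compare $y$ with $2^k-1$ vertical lines. The classical method minimizes $J$ over $k$ of these lines, one after another. Each line costs up to $T$ evaluations.

Our solver works on all the lines together. In one pass, each line looks $k$ levels ahead and reports the points where it crosses those comparisons. There are $2^{O(k)}$ such points in total, and $O(k)$ probes exclude them all from $\Kcal$. Every line then advances $k$ levels. After $\lceil T/k\rceil$ passes, all the lines are done. Thus, $O(T)$ evaluations settle $k$ comparisons instead of one.

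\section{The lower bound}
\label{sec:lower}

We now build evaluators whose critical regions can be discovered only in a prescribed order. Let $d\ge1$, $B\ge1$, $m\ge8$ and $\ell$ be integers with
\begin{equation}
\label{eq:params}
2^\ell\ge m^2B^{d-1}.
\end{equation}

The instance is a sequence of \emph{stages}, each of which acts on one coordinate. A \emph{block of order $1$} consists of $m$ \emph{short} stages that act on coordinate $1$. For $j\ge2$, a \emph{block of order $j$} has the form
$$\beta_1,\ s_1,\ \beta_2,\ s_2,\ \ldots,\ \beta_B,\ s_B,$$
where each $\beta_i$ is a block of order $j-1$, and each $s_i$ is a \emph{long} stage that acts on coordinate $j$. The instance is one block of order $d$. Number its stages $1,\ldots,S$ in order, and let $j(s)$ be the coordinate of stage $s$. There are $M:=mB^{d-1}$ short stages.

Each stage $s$ has a \emph{secret} $p_s$. It is one bit for a short stage, and a string of $\ell$ bits for a long stage. The secrets are uniform and independent. Each coordinate has a \emph{current interval}, initially $[0,1]$. Stage $s$ divides the current interval of coordinate $j(s)$ into $2$ or $2^\ell$ equal cells, each of the form $[a,b)$. Let $C_s$ be the cell indexed by $p_s$. Its closed middle third $I_s$ becomes the new current interval. The length $|C_s|$ does not depend on the secrets. Set $w_1:=1$ and $w_{s+1}:=w_s|C_s|/3$, and define
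\begin{equation}
\label{eq:J}
J(y):=\max_{1\le s\le S}\ w_s\operatorname{dist}\left(y_{j(s)},I_s\right),\qquad y\in\Ycal:=[0,1]^d.
\end{equation}
This function is a maximum of affine functions. Its minimum is zero, and its minimizers form a box. The first coordinate of any minimizer determines all the short secrets.

\subsection{An evaluator for the instance}

Although there are exponentially many stages, $J$ can be evaluated with few comparisons. Define
$$Z_0:=\Ycal,\qquad Z_s:=\{y\in\Ycal\mid y_{j(r)}\in C_r\text{ for all }r\le s\}.$$
The cells on each coordinate are nested. Hence, $Z_s$ is a box, and testing membership in it takes at most $2d$ comparisons. Let $\sigma(y)$ be the least $s$ with $y\notin Z_s$, or $S$ if there is none.

The procedure $\textsc{Locate}(\beta)$ below assumes that $y\in Z_{a-1}$, where $a$ is the first stage of the block $\beta$. It returns ``pass'' if $y\in Z_s$ for every stage $s$ of $\beta$, and returns $\sigma(y)$ otherwise.

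\medskip\noindent\emph{If $\beta$ has order $1$:}
\begin{enumerate}
\item Read a string $u$ of $m$ bits from $y_1$. To do so, start with the current interval of coordinate $1$ before stage $a$. Repeat $m$ times: compare $y_1$ with the midpoint, note the half that it selects, and pass to the middle third of that half.
\item Make $m$ idle comparisons.\footnote{An idle comparison has the label $g\equiv1$. Its unreachable child is a leaf labeled $0$. These comparisons stand for work that the program does after reading $u$.}
\item \emph{Consult} the secrets of $\beta$ in order. Let $e$ be the first stage whose secret differs from its bit in $u$, or the last stage of $\beta$ if there is none.
\item For $s=a,\ldots,e$, test whether $y_1\in C_s$, and return the first $s$ that fails. If none fails, return ``pass'' if $u$ matched all the secrets, and return $e$ otherwise.
\end{enumerate}

\noindent\emph{If $\beta=(\beta_1,s_1,\ldots,\beta_B,s_B)$ has order $j\ge2$,} do the following for $i=1,\ldots,B$, and return ``pass'' if the loop ends.
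\begin{enumerate}
\item Read a string $u$ of $\ell$ bits, by a binary search for $y_j$ among the $2^\ell$ cells of stage $s_i$.
\item \emph{Check} whether $u=p_{s_i}$. If so, test whether $y\in Z_{s_i}$. If both hold, continue with the next $i$.
\item Otherwise, call $\textsc{Locate}(\beta_i)$. Return its answer if that is a stage, and return $s_i$ if it is ``pass''.
\end{enumerate}

The evaluator calls \textsc{Locate} on the whole instance, and so obtains $\sigma=\sigma(y)$; ``pass'' means $\sigma=S$. It then computes the maximum in \eqref{eq:J} over only a few stages: $\sigma$ itself, and the last stage before $\sigma$ on each coordinate. Its tree consists of all outcome sequences of this program, including those that no point follows.

\begin{lemma}
\label{lem:eval}
This program is an evaluator for $J$. Its depth is at most
$$T_0:=4m+(d-1)B(\ell+2d)+2d+2.$$
\end{lemma}

See Appendix \ref{app:eval} for the proof.

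\subsection{Analysis of the instance}

The box $Z_{s_i}$ summarizes all the stages of $\beta_i$, so the evaluator can skip that block with one test. A solver could skip it too, if it saw the test. However, the test lies behind the secret $p_{s_i}$, which the evaluator discloses only after $\beta_i$ has been passed. The secret is too long to guess. The solver must therefore work through every block. Appendix \ref{app:lower} makes this argument precise.

\begin{theorem}
\label{thm:lower}
Under \eqref{eq:params}, every randomized solver that is correct with probability at least $2/3$ on each of these instances takes at least $m^2B^{d-1}/100$ steps in expectation on one of them.
\end{theorem}

Theorem \ref{thm:main} follows from Theorems \ref{thm:upper} and \ref{thm:lower} by choosing the parameters; see Appendix \ref{app:main}. The two bounds meet for a simple reason. A solver can afford to enumerate secrets of $c\log T$ bits for a small $c$, and cannot for a large $c$. An evaluator of depth $T$ thus has room for $\Theta(T/\log T)$ effective secrets on each of $d-1$ coordinates.

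\begin{remark}
\label{rem:sep}
The bound carries over to the separation routines of \cite{NPT}. Consider the nonempty polytope $X:=\{y\in[0,1]^d\mid J(y)=0\}$. First test the $2d$ bounds on $y$, and report a violated one if there is any. Then, run the evaluator, and test the sign of its output $f$. Report that $y\in X$ if $f(y)\le0$, and report the inequality $f\le0$ otherwise. That inequality is valid for $X$, because $f$ is one of the affine functions in the maximum \eqref{eq:J}. With the parameters of Theorem \ref{thm:main}(c), this routine makes $O(d^2)$ affine comparisons. A step on it can be simulated with at most one step on the evaluator, and a point of $X$ minimizes $J$. Hence, finding a point of $X$ takes at least $2^d/4$ steps. The equivalence of separation and optimization \cite{GLS} therefore has no strongly polynomial black-box version.
\end{remark}

Our results have some limitations. The upper bound counts steps of the evaluator. The solver also solves linear programs and computes centerpoints. That work is polynomial in $T$ for fixed $d$, but we do not claim that it obeys the same bound. The lower bound applies to the running time of any solver, but not to methods that read the text of the program. Its instances store exponentially many rational constants of exponential length. Long constants are unavoidable here, since the ellipsoid method is polynomial in their length.

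\section{Conclusion}
\label{sec:conclusion}

We determined the number of steps that parametric search needs in every fixed dimension, up to a constant factor. Exploring the critical regions of many subproblems together saves a factor $\log^{d-1}T$ over the classical methods. No further saving is possible, even with randomization, and the dependence on the dimension is exponential. For $d\ge\sqrt T$, Theorem \ref{thm:main}(c) gives $Q(d,T)\ge2^{\Omega(\sqrt T)}$, while inspecting the whole tree gives $Q(d,T)\le2^{T+1}$. We leave that gap open.

\appendix

\section{Proofs of Lemmas \ref{lem:regions} and \ref{lem:walls}}
\label{app:lemmas}

\emph{Lemma \ref{lem:regions}.} Let $U^\nu$ be the set of points of $\Ycal$ that reach $\nu$. It is defined by weak and strict linear inequalities. If it is nonempty, then its closure is obtained by making them all weak. Thus, $\Pcal^\nu$ is the closure of $U^\nu$ when $\nu$ is regular. The set $U^\nu$ is the union of the corresponding sets of its children. The set of an irregular child is convex and has no interior, so it lies in a hyperplane. The polytopes of the regular children therefore cover a dense subset of the full-dimensional polytope $\Pcal^\nu$. Being closed, they cover all of it.

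For a regular leaf, $J=f_\lambda$ on $U^\lambda$, and hence on $\Pcal^\lambda$ by continuity. The convex function $J-f_\lambda$ vanishes near an interior point of $\Pcal^\lambda$. That point is a local, and hence a global, minimizer of it. So, $f_\lambda\le J$ on $\Ycal$.

\medskip\noindent\emph{Lemma \ref{lem:walls}.} Choose $x\in\Kcal\cap R$ and a successor $\mu$ with $x\in\Pcal^\mu$. Suppose that some $x'\in\Kcal\cap R$ is not in $\Pcal^\mu$. The segment from $x$ to $x'$ lies in $\Kcal\cap R\subseteq\Pcal^\nu$. Let $z$ be its last point in $\Pcal^\mu$. Within $\Pcal^\nu$, the polytope $\Pcal^\mu$ is defined by the finitely many comparisons between $\nu$ and $\mu$. The weak inequality of one of them, say $g$, holds at $z$ and fails at points of the segment arbitrarily close to $z$. Then, $g(z)=0$, and $g$ does not vanish identically on $R$. Hence, $z$ lies both in $\Kcal$ and in the polytope of a wall, a contradiction.

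\section{Proof of Theorem \ref{thm:upper}}
\label{app:upper}

We show by induction on $j$ that $\textsc{Explore}(\Tcal,j)$ returns, and that $\Kcal$ then misses the polytope of every task given to it.

For $j=0$, each probe multiplies $|X|$ by at most $1-1/(d+1)$, by \eqref{eq:cut} and Rado's theorem. A call with $n\ge1$ tasks therefore makes at most $1+(d+1)\ln n$ probes.

Let $j\ge1$. By \eqref{eq:cut}, step \ref{step:delete} removes every task whose node was recorded in step \ref{step:record}. The remaining nodes are internal. Their walls have dimension at most $j-1$, so $\Kcal$ misses them after step \ref{step:call}. Lemma \ref{lem:walls} then applies, and step \ref{step:advance} leaves $\Kcal\cap R$ unchanged. Since $\Kcal$ never grows, a task is deleted only when $\Kcal$ misses its original polytope. Each execution of step \ref{step:advance} moves every task down $k$ levels or to a leaf. After $t$ executions, all remaining tasks are at leaves, and the call returns. This completes the induction. The outermost call ends with $\Kcal=\emptyset$, and so $y^*$ is optimal.

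Next, we count the steps. A call with $j\ge1$ executes steps \ref{step:look} and \ref{step:call} at most $t$ times, and its number of tasks never increases. Hence, there are at most $t^{d-j}$ calls with parameter $j$, each with at most $N^{d-j}$ tasks. Step \ref{step:look} inspects fewer than $2^{k+1}\le2N$ nodes per task. Its total cost is at most
$$\sum_{j=1}^d t^{d-j}\cdot t\cdot N^{d-j}\cdot 2N\ \le\ 2d\,(tN)^d.$$
The calls with $j=0$ make at most $t^d\left(1+d(d+1)\ln N\right)$ probes. Each probe takes at most $T+1$ steps, and $\ln N\le2k$. Apart from the inspection of the root, no other operation takes a step. The bound follows.

\section{Proof of Lemma \ref{lem:eval}}
\label{app:eval}

We first verify \textsc{Locate}, by induction on the order of $\beta$.

Let $\beta$ have order $1$. Its stages constrain only $y_1$, and $y\in Z_{a-1}$. Hence, the first failed test in step 4, if there is one, is at stage $\sigma(y)$. Suppose that no test fails, so that $y_1\in C_s$ for $s=a,\ldots,e$. By induction on $s$, step 1 used the true current interval at each of these stages and read the bit $p_s$. Thus, there is no mismatch at $e$. It follows that $e$ is the last stage of $\beta$, and the procedure correctly returns ``pass''.

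Let $\beta$ have order $j\ge2$. At the start of iteration $i$, the point $y$ lies in $Z_s$ for all stages $s$ before $\beta_i$. If $y\in Z_{s_i}$, then $y_j\in C_{s_i}$, and both conditions of step 2 hold. Otherwise, step 3 is reached, and $\sigma(y)$ is either a stage of $\beta_i$ or equal to $s_i$. The recursive call distinguishes these cases.

Now write $\varphi_s(y):=w_s\operatorname{dist}(y_{j(s)},I_s)$ and $\sigma:=\sigma(y)$. Suppose that $r<r'<\sigma$ and $j(r)=j(r')$. Then, $y_{j(r)}\in C_{r'}\subseteq I_r$, and so $\varphi_r(y)=0$. Suppose instead that $r>\sigma$. Then, $y_{j(\sigma)}\notin C_\sigma$, which gives
$$\varphi_\sigma(y)\ge w_\sigma|C_\sigma|/3=w_{\sigma+1}\ge w_r\ge\varphi_r(y).$$
Hence, the at most $d+1$ stages that the evaluator retains attain the maximum in \eqref{eq:J}. Each $\varphi_s$ is the maximum of zero and two affine functions. The last phase therefore selects the largest of at most $2d+3$ affine functions, with at most $2d+2$ comparisons.

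A call of order $1$ makes at most $4m$ comparisons. A call of higher order makes at most $B(\ell+2d)$ comparisons and at most one recursive call. Adding these bounds gives $T_0$.

\section{Proof of Theorem \ref{thm:lower}}
\label{app:lower}

\emph{How the evaluator uses the secrets.} Follow any outcome sequence of the program, whether or not a point realizes it. Maintain a counter $c$, initially zero, and raise it by the following rules. A rule has no effect if $c$ is already larger.
\begin{enumerate}
\item[(R1)] When a check of the long stage $s$ succeeds, raise $c$ to $s$.
\item[(R2)] After a consultation, raise $c$ to $e$.
\item[(R3)] When a recursive call $\textsc{Locate}(\beta_i)$ returns ``pass'', raise $c$ to $s_i$.
\end{enumerate}
Three properties follow by induction along the execution.
\begin{itemize}
\item When a call on $\beta$ starts, $c$ is at least the stage just before $\beta$. When iteration $i$ starts, $c$ is at least the stage just before $\beta_i$. For $i>1$, this is due to (R1).
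\item When a call returns a stage $s$, we have $c\ge s$. This is due to (R2) and (R3).
\item When a call on $\beta$ returns ``pass'', $c$ is at least the last stage of $\beta$. This is due to (R1) and (R2). In particular, (R3) is applied only when $c\ge s_i-1$.
\end{itemize}
The reading in step 1 depends only on the stages before $\beta$ in a call of order $1$. In a call of higher order $j$, it depends only on the stages before $\beta_i$, because $\beta_i$ does not act on coordinate $j$. The membership tests and the last phase involve only stages up to $c$. A consultation reads no secret beyond $e$. Consequently, the label of a node, and whether it is a leaf, are determined by the path to it, the outcomes of the checks on that path, and $p_1,\ldots,p_c$. Here, $c$ is the value of the counter at that node.

\medskip\noindent\emph{A referee.} Fix a deterministic solver that takes at most $q:=\lfloor mM/40\rfloor$ steps. We may assume that it never inspects a node twice. A referee, who knows the secrets, reveals a growing prefix $p_1,\ldots,p_\kappa$ of them, starting from $\kappa=0$. Whenever stage $\kappa+1$ is long, the referee reveals its secret at once. Thus, either $\kappa=S$ or stage $\kappa+1$ is short.

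Between a node and its child, the program makes at most one check or one consultation. When the solver inspects that child, the referee acts as follows.
\begin{itemize}
\item For a check of a stage $s>\kappa$, the referee announces the outcome. If the check succeeds, we call the solver \emph{lucky} and stop.
\item For a consultation with $e>\kappa$, the referee reveals $p_{\kappa+1},\ldots,p_e$, one at a time.
\end{itemize}
Unless the solver is lucky, $c\le\kappa$ at every inspected node. Indeed, (R1) is applied only with $s\le\kappa$, and the referee keeps up with (R2). Rule (R3) is applied only when $\kappa\ge c\ge s_i-1$. Since $s_i$ is long, $\kappa\neq s_i-1$, and so $\kappa\ge s_i$. Hence, the announcements of the referee determine everything that the solver sees.

Each announcement concerns a single secret, which is chosen on the basis of the earlier announcements. Conditioned on the announcements, the unrevealed secrets are therefore independent. The short ones are uniform. Each long one is uniform over the strings that no check has refuted.

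\medskip\noindent\emph{The probability of success.} There are at most $q$ checks, and $2^\ell\ge mM\ge40q$ by \eqref{eq:params}. Thus, the solver is lucky with probability at most $q/(2^\ell-q)\le1/39$.

Each consultation is preceded by its own chain of $m$ idle nodes, all of which the solver has inspected. So, there are at most $q/m$ consultations. A consultation starts with $\kappa\ge a-1$, so it reveals only secrets of its own block of order $1$, and it stops at the first one that differs from $u$. Given the past, it reveals at most two short secrets in expectation. The expected total number of revealed short secrets is at most $2q/m\le M/20$. By Markov's inequality, at least $M/2$ of them are revealed with probability at most $1/10$.

In the remaining case, more than $M/2\ge4$ short secrets are still uniform when the solver answers. A minimizer determines them all, so the answer is correct with conditional probability at most $1/16$. Altogether, the solver succeeds with probability at most
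$$\frac1{39}+\frac1{10}+\frac1{16}<\frac15.$$

Finally, consider a randomized solver with success probability at least $2/3$, and at most $E$ expected steps, on each instance. Run it on the random instance, and stop it after $q$ steps. The bound above holds for every fixing of its random choices. The solver needs more than $q$ steps with probability at most $E/(q+1)\le40E/(mM)$. Hence, $2/3\le1/5+40E/(mM)$, which gives
$$E\ge\frac{7mM}{600}>\frac{m^2B^{d-1}}{100}.$$

\section{Proof of Theorem \ref{thm:main}}
\label{app:main}

\emph{Upper bounds.} For fixed $d$ and $T\ge4^d$, take $k:=\lfloor(\log T)/(2d)\rfloor$. Then, $N^d\le4^{kd}\le T$ and $t\le2T/k$. Theorem \ref{thm:upper} gives
$$O\left(d^2kT\,(2T/k)^d\right)=O\left(T^{d+1}/\log^{d-1}T\right)$$
steps. For arbitrary $d$ and $T\ge2$, the choice $k=1$ gives $O(d(2T)^d+d^2T^{d+1})=T^{O(d)}$ steps.

\medskip\noindent\emph{Lower bounds.} Suppose that $T\ge64$ and $T\ge12d^2\log T$. Take
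$$m:=\left\lfloor\frac T8\right\rfloor,\qquad B:=\left\lfloor\frac{T}{12d^2\log T}\right\rfloor,\qquad \ell:=\lceil(d+1)\log T\rceil.$$
Then, $m\ge8$, $B\ge1$, and $2^\ell\ge T^{d+1}\ge m^2B^{d-1}$. Since $\log T\ge6$, we have $\ell+2d\le3d\log T$ and $2d+2\le T/4$. Hence, $T_0\le T/2+T/4+T/4=T$. Also, $m\ge T/9$ and $B\ge T/(24d^2\log T)$. Lemma \ref{lem:eval} and Theorem \ref{thm:lower} yield
$$Q(d,T)\ \ge\ 10^{-4}\,T^2\left(\frac{T}{24d^2\log T}\right)^{d-1}.$$
For fixed $d$, this proves (a). If $d\le T^{1/2-\varepsilon}$ and $T$ is large, then the ratio in parentheses is at least $T^\varepsilon$. That proves (b).

For (c), take $m:=8$, $B:=2$ and $\ell:=d+5$. Then, \eqref{eq:params} holds with equality, and $T_0=6d^2+6d+24\le36d^2$. Theorem \ref{thm:lower} gives
$$Q(d,36d^2)\ge 2^{d+5}/100\ge2^d/4.$$
Adding coordinates on which $J$ does not depend, or allowing more depth, cannot decrease $Q$. So, $Q(d,T)\ge2^{\Omega(\min\{d,\sqrt T\})}$ also follows.

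\end{document}
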